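\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

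\title{Calabi-Yau manifolds and degenerations at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete $\partial\bar\partial$-exact Calabi-Yau manifold with Euclidean volume growth degenerates to its tangent cone at infinity in one step, with no assumption on the curvature or on the singularities of the cone. This solves the ``no semistability at infinity'' problem of Sun-Zhang for such metrics.

The main estimate is that the volume ratio converges at a polynomial rate. As applications we find the exact growth of holomorphic functions, and we describe the manifolds whose tangent cone is a given hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

To classify complete Calabi-Yau manifolds with Euclidean volume growth, one needs to know how such a manifold $(M,\omega)$ is related to its tangent cone at infinity. Suppose that $\omega$ is $\partial\bar\partial$-exact. This holds for every K\"ahler form on $\C^n$, and more generally on a Stein manifold with $H^2(M,\R)=0$. The ring $\cO$ of holomorphic functions of polynomial growth is filtered by the order of growth, and Donaldson-Sun showed that the cone is reached from this filtration in two steps.

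\begin{theorem}\cite{DS}\label{thm:twostep}
The tangent cone at infinity $\cC$ is unique, and is a normal affine variety. The manifold $M=\Spec\cO$ degenerates to $W=\Spec\gr\cO$, and $W$ degenerates equivariantly to $\cC$.
\end{theorem}

The same picture holds at a singular point of a K\"ahler-Einstein limit space \cite{DS} and along the K\"ahler-Ricci flow on a Fano manifold \cite{CSW}; see \cite{SZ2,HMQWZ} for a common algebraic framework. In those settings the intermediate variety may be strictly semistable, and the second step is then needed. Sun-Zhang \cite{SZ} discovered that at infinity it is not needed, provided that the curvature decays quadratically, or equivalently that $\cC$ has a smooth link. They raised the problem of removing this hypothesis. The hypothesis is restrictive: it fails for the metrics on $\C^n$ of Li, Conlon-Rochon and Sz\'ekelyhidi \cite{Li,CR,Sz1}. For singular cones the results known to us concern particular cones \cite{Sz2} or metrics with large symmetry groups \cite{Ng}. Our main result removes the hypothesis.

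\begin{theorem}\label{thm:main}
Let $M$ be a complete $\partial\bar\partial$-exact Calabi-Yau manifold with Euclidean volume growth. Then $\gr\cO$ is isomorphic, as a graded ring, to the coordinate ring of $\cC$. That is, $W\cong\cC$.
\end{theorem}

We deduce this from a rate of convergence. Write $\Theta(R)=R^{-2n}\Vol B(p,R)$, which decreases to a limit $\Theta_\infty>0$.

\begin{theorem}\label{thm:rate}
Under the same assumptions there are $C,\alpha>0$ such that $\Theta(R)-\Theta_\infty\leq CR^{-\alpha}$ for $R\geq1$.
\end{theorem}

For Ricci-flat manifolds whose tangent cone has a smooth link, convergence to the cone is polynomial in the integrable case \cite{CT}, logarithmic in general \cite{CM}, and polynomial in the Calabi-Yau case \cite{SZ}. We know of no earlier general rate for singular links.

Our approach is modelled on the work of Dervan-Sz\'ekelyhidi \cite{DeSz} on the K\"ahler-Ricci flow, which builds on \cite{TZZZ,He}. There, the H-invariant of any degeneration bounds the entropy of every metric from above, by Jensen's inequality. The degeneration produced by the flow has exactly the limiting entropy as its invariant, so its bound is sharp. We apply this reasoning to the volume ratio, which is the elliptic counterpart of the entropy, and to the degeneration $W$. If $M$ itself carried the Euler vector field of $W$, we would expect the sharp bound $\Theta(R)\leq\Theta_\infty$. But $R\to\infty$ corresponds to running the flow backwards, and monotonicity gives $\Theta(R)\geq\Theta_\infty$. Thus $\Theta(R)-\Theta_\infty$ should be controlled by the failure of the Euler field to lift to $M$, which is polynomially small.

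There are two difficulties in making this precise. The first is to construct an approximate Euler field with polynomially small errors, even near the singular set of $\cC$. The second is that $\omega$ is not invariant under this field, so that the Hamiltonian is complex and Jensen's inequality does not apply. We replace it by the second order expansion of a Bott residue, and show that the quadratic term has the right sign.

Theorem~\ref{thm:main} has the following consequences. The first rules out logarithmic corrections to the growth of holomorphic functions.

\begin{corollary}\label{cor:growth}
If $f\in\cO$ is non-zero and has order of growth $d$, then $C^{-1}R^d\leq\sup_{B(p,R)}|f|\leq CR^d$ for some $C$ and all $R\geq 1$.
\end{corollary}

The second is a step towards extending the classification of Conlon-Hein \cite{CH} to singular cones.

\begin{corollary}\label{cor:hyp}
Suppose that $\cC=\{P=0\}\subset\C^{n+1}$, where the coordinates are homogeneous functions on $\cC$ and $P$ is an irreducible weighted homogeneous polynomial. Then $M\cong\{P+Q=0\}$ for a polynomial $Q$ of strictly smaller weighted degree. In particular the threefold $\{x_1^2+x_2^2+x_3^2=z^4+1\}$ has no complete Calabi-Yau metric with tangent cone $\C\times\C^2/\{\pm1\}$ at infinity.
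\end{corollary}

Theorem~\ref{thm:twostep} leaves this example undecided, since the $A_3$ singularity degenerates equivariantly to this cone.

We do not treat metrics which are not $\partial\bar\partial$-exact. The theorem of Sun-Zhang allows these, so it is not contained in ours.

\

\noindent{\bf Notation and conventions:} Calabi-Yau means K\"ahler with a parallel holomorphic volume form $\Omega$. We assume that $M$ is not flat, as otherwise $M=\C^n$; in particular $n\geq2$. We fix $p\in M$ and put $r=d(p,\cdot)$, $\rho=r^2/2$ and $B_R=B(p,R)$. A \emph{potential} is a real function $\varphi$ with $\ddb\varphi=\omega$, so $\Delta\varphi=2n$, and $\varphi_0$ is a fixed global potential. We write $\nabla^{1,0}u=g^{i\bar j}u_{\bar j}\partial_i$ and $Z=\nabla^{1,0}\rho$, on both $M$ and $\cC$. Working \emph{at scale $R$} means dividing $g$, $\rho$ and the potentials by $R^2$, while leaving vector fields unchanged. The Sobolev inequality, the mean value inequality and the Cheng-Yau gradient estimate hold with constants independent of the scale. Since $M$ is Ricci-flat,
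\begin{equation}\label{eq:bochner}
\int\langle\nabla X,\nabla Y\rangle=2\int\langle\db X,\db Y\rangle
\end{equation}
for $(1,0)$-vector fields $X,Y$ with $Y$ compactly supported. Finally $\|f\|_R^2$ is the average of $|f|^2$ over $B_R$.

\section{The degeneration at infinity}

\subsection{Analytic aspects}

For a non-zero $f\in\cO$ let
\[d(f)=\limsup_{R\to\infty}\frac{\log\sup_{B_R}|f|}{\log R}.\]
We put $d(0)=-\infty$ and $\cO_{\leq d}=\{f:d(f)\leq d\}$. We use the results of Donaldson-Sun in the following form. See \cite[Sections 2 and 3.4]{DS}, and also \cite{Liu,Sz2} for the $\partial\bar\partial$-exact setting.

\begin{theorem}\label{thm:DS}
\begin{itemize}
\item[(i)] Let $x_i\in M$ and $s_i>0$. Along a subsequence, $(M,s_i^{-2}g,x_i)$ converges to a pointed space $(Y,y)$, and the following holds for some $\sigma>0$ and some positive integer $k$. On the rescaled balls $B(x_i,\sigma)$ there are holomorphic functions $\sigma_i$ with $ks_i^{-2}\varphi_0-\log|\sigma_i|^2$ uniformly bounded, and holomorphic maps $G_i$ to a fixed Euclidean space which converge uniformly to an injective map on $B(y,\sigma)$.
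\item[(ii)] The convergence of $(M,R^{-2}g,p)$ to $\cC$ is smooth on $\cC_{reg}$. The field $Z$ generates a holomorphic $\C$-action on $\cC$ by dilations and isometries. The coordinate ring of $\cC$ is $\bigoplus_d\cA_d$, where $\cA_d$ is the space of holomorphic functions with $Zf=d\,f$, and $d$ ranges over a discrete set. Holomorphic functions on $\cC_{reg}$ extend to $\cC$, and those on a ball about the vertex are sums of homogeneous ones.
\item[(iii)] For each $d$ we have $\dim\cO_{\leq d}=\dim\cA_{\leq d}$. If $R_i\to\infty$, then any $\|\cdot\|_{R_i}$-orthonormal bases of $\cO_{\leq d}$ subconverge, locally uniformly at scale $R_i$, to an orthonormal basis of $\cA_{\leq d}$. The ring $\gr\cO$ is finitely generated, and $M=\Spec\cO$.
\end{itemize}
\end{theorem}

Arguing by contradiction and then rescaling, (i) gives a constant $\Lambda_0$ with the following property. For all $x\in M$ and $s>0$ there are $k\in[\Lambda_0^{-1},\Lambda_0]$ and a holomorphic function $\sigma_{x,s}$ such that
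\begin{equation}\label{eq:potential}
\big|ks^{-2}\varphi_0-\log|\sigma_{x,s}|^2\big|\leq\Lambda_0\quad\text{on }B(x,3s).
\end{equation}
In particular $B(x,3s)$ carries a potential bounded by $\Lambda_0^2s^2$.

Let $\ell(x)=\sup\{s:|\mathrm{Rm}|\leq s^{-2}\text{ on }B(x,s)\}$ be the curvature scale. It is $1$-Lipschitz, so $\ell\leq C(1+r)$. By Cheeger-Naber \cite{CN}, at every scale we have
\begin{equation}\label{eq:CN}
\int_{B_4}\ell^{-3}\leq C.
\end{equation}
Consequently $\cC$ has cutoff functions $\zeta_j\to1$, vanishing near the singular set, with $\nabla\zeta_j\to0$ in $L^2_{loc}$.

We need to know that the functions in $\cO$ detect tangent vectors, with a loss which is only polynomial in $\ell$. Estimates in a similar spirit appear in \cite{GKSS}.

\begin{lemma}\label{lem:jet}
There is a constant $\Lambda$ such that if $h$ is holomorphic on $B(x,s)$ with $|h|\leq1$, then there is a holomorphic $h'$ on $B(x,2s)$ with $|h'|\leq\Lambda$ and $dh'(x)=dh(x)$.
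\end{lemma}

\begin{proof}
It suffices to find a uniform bound along a subsequence of any sequence $(x_i,s_i,h_i)$. Work at scale $s_i$, and take $G_i$ and $\sigma<1$ from Theorem~\ref{thm:DS}(i), with $G_i(x_i)=0$. For some $\eta>0$ and all large $i$ we have $|G_i|>2\eta$ where $\sigma/4\leq d(x_i,\cdot)\leq\sigma/2$. Let $\tau$ be a cutoff function equal to $1$ on the Euclidean $\eta$-ball and supported in the $2\eta$-ball. Put $\tau_i=\tau\circ G_i$ on $B(x_i,\sigma/4)$, extended by zero, and $\psi_i=(n+1)\tau_i\log|G_i|^2$. The gradient estimate gives $\ddb\psi_i\geq-C_1\omega$.

Let $k_i$ and $\hat\sigma_i=\sigma_{x_i,s_i}$ be as in \eqref{eq:potential}, and fix an integer $q\geq\Lambda_0(C_1+1)$. H\"ormander's theorem \cite{Dem} on the Stein manifold $M$, with weight $qk_i\varphi_0+\psi_i$, gives a solution of $\db u_i=\hat\sigma_i^qh_i\db\tau_i$ whose weighted $L^2$-norm is uniformly bounded. The pole of the weight forces $u_i$ to vanish to second order at $x_i$. So $h_i'=\tau_ih_i-\hat\sigma_i^{-q}u_i$ has the required derivative. It is holomorphic and bounded in $L^2$ on $B(x_i,3)$, hence bounded on $B(x_i,2)$.
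\end{proof}

\begin{proposition}\label{prop:nondeg}
There are $D,A\geq1$ and $c>0$ such that for all large $R$ the following holds at scale $R$. For $x\in B_1$ and $v\in T_x^{1,0}M$ there is $f\in\cO_{\leq D}$ with $\|f\|_R=1$ and $|v(f)|\geq c\,\ell(x)^A|v|$.
\end{proposition}

\begin{proof}
Since $M$ is non-collapsed, there are holomorphic coordinates of uniform size at scale $\ell(x)$. So there is a holomorphic $h$ on $B(x,c\ell(x))$ with $|h|\leq1$ and $|v(h)|\geq c|v|$. Applying Lemma~\ref{lem:jet} at most $C+|\log_2\ell(x)|$ times and normalising, we obtain a holomorphic $h$ on $B(x,1)$ with $|h|\leq1$ and $|v(h)|\geq c\,\ell(x)^A|v|$. It remains to find $f\in\cO_{\leq D}$ with $df(x)=dh(x)$ and $\|f\|_R\leq C$.

Choose $D_0$ so that $\cA_{\leq D_0}$ generates the coordinate ring of $\cC$, and let $e$ be the map given by an orthonormal basis of $\cO_{\leq D_0}$. As $R\to\infty$ it subconverges to a proper embedding of $\cC$, unique up to a unitary map. So $|e-e(x)|\geq c$ where $1/4\leq d(x,\cdot)\leq1/2$, and for some fixed $\lambda$ we have $\min_{\partial B_\lambda}|e|>2\max_{B_2}|e|$.

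Let $\varphi$ be a uniformly bounded potential on $B_{2\lambda}$. There are bounded constants $A_0,A_1$, with $A_0>0$ fixed, such that $A_0\log|e|^2-A_1$ is smaller than $\varphi$ on $B_2$ and larger than $\varphi$ near $\partial B_\lambda$. Let $\psi$ be the maximum of these two functions on $B_\lambda$, and $A_0\log|e|^2-A_1$ elsewhere. The weight $\psi+(n+1)\log|e-e(x)|^2$ is plurisubharmonic on $M$, with curvature at least $\omega$ on $B_2$.

Let $\tau$ be a cutoff function equal to $1$ on $B(x,1/4)$ and supported in $B(x,1/2)$. Solve $\db u=h\db\tau$ with this weight and put $f=\tau h-u$. As before $df(x)=dh(x)$ and $\|f\|_R\leq C$. The growth of the weight and the mean value inequality give $d(f)\leq(D_0+1)(A_0+n+1)$.
\end{proof}

\subsection{Algebraic aspects}

Fix $D$ so large that Proposition~\ref{prop:nondeg} holds, $\cO_{\leq D}$ generates $\gr\cO$, and $\cA_{\leq D}$ generates the coordinate ring of $\cC$. Put $E=\cO_{\leq D}$. Choose a basis $F_0=1,F_1,\dots,F_N$ of $E$ adapted to the filtration, with non-decreasing degrees $d_a=d(F_a)$. Define $\xi\in\mathrm{End}(E)$ by $\xi F_a=d_aF_a$. Let $(e_a^R)$ be the basis obtained from $(F_a)$ by the Gram-Schmidt process for $\|\cdot\|_R$. By Theorem~\ref{thm:DS}(iii), each subsequential limit $e_a^\infty$ lies in $\cA_{d_a}$, and
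\begin{equation}\label{eq:supE}
\sup_{B_1}(|f|+|\nabla f|)\leq C\|f\|_R\quad\text{at scale $R$, for } f\in E.
\end{equation}

\begin{lemma}\label{lem:basis}
As $R\to\infty$ we have $\|\xi e^R_a-d_ae^R_a\|_R\to0$. The matrix relating the bases $(R^{-d_a}F_a)$ and $(e_a^R)$, and its inverse, have norm at most $R^{o(1)}$.
\end{lemma}

\begin{proof}
Let $\mathbf d=\mathrm{diag}(d_a)$ and write $F=T_Re^R$, with $T_R$ lower triangular. Homogeneity of the limits gives $T_{2R}=T_R(2^{\mathbf d}+o(1))$. Group the indices into blocks according to degree, and write $T_R=S_RN_R$ with $S_R$ block diagonal and $N_R$ block unipotent.

Then $S_{2R}=S_R(2^{\mathbf d}+o(1))$. Since $\mathbf d$ is scalar on each block, $R^{-\mathbf d}S_R$ and its inverse have norm at most $R^{o(1)}$. Also $N_{2R}=(2^{-\mathbf d}+o(1))N_R(2^{\mathbf d}+o(1))$. Conjugation by $2^{\mathbf d}$ strictly contracts the entries below the diagonal blocks, so $N_R\to\mathrm{Id}$. Finally $\xi e^R=N_R^{-1}\mathbf d\,N_Re^R$.
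\end{proof}

For an $n$-tuple $I=(a_1,\dots,a_n)$ in $\{1,\dots,N\}$ put $d_I=\sum_k d_{a_k}$ and $dF_I=dF_{a_1}\wedge\dots\wedge dF_{a_n}$. Define a holomorphic function $J_I$ and a holomorphic vector field $U_I$ by
\[dF_I=J_I\Omega,\qquad\iota_{U_I}\Omega=\sum_k(-1)^{k-1}d_{a_k}F_{a_k}\,dF_{I\setminus a_k}.\]
Then $\dv U_I=d_IJ_I$, and $d(J_I)\leq d_I-n$ by the gradient estimate. The functions
\[K_{Ia}=U_I(F_a)-d_aF_aJ_I\]
measure the failure of the weighted Euler field of $\C^N$ to be tangent to $M$. The next lemma is where the symmetry of $W$ is used.

\begin{lemma}\label{lem:drop}
We have $d(K_{Ia})<d_I+d_a-n$.
\end{lemma}

\begin{proof}
The classes $\bar F_a\in\gr\cO$ embed $W$ in $\C^N$. The scheme $W$ is reduced because $d(f^k)=kd(f)$, and it has dimension $n$ because it has the Hilbert function of $\cC$. Let $\bar J_I$ be the class, possibly zero, of $J_I$ in degree $d_I-n$. These are the components of a map $\bar J:W\to\Lambda^n\C^N$.

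A weighted homogeneous polynomial $\bar P$ vanishing on $W$ is the top part of some $P$ with $P(F)=0$. For each $(n-1)$-tuple $I'$ we have $\sum_a\partial_aP(F)J_{aI'}=0$, and the top degree part of this identity is $\sum_a\partial_a\bar P(\bar F)\bar J_{aI'}=0$. So at a smooth point $y\in W$ we have $\bar J(y)\in\Lambda^nT_yW$. The vector $(d_ay_a)_a$ is tangent to $W$, so its wedge product with $\bar J(y)$ vanishes. Up to sign, the components of this wedge product are the classes of the $K_{Ia}$ in degree $d_I+d_a-n$. They vanish because $W$ is reduced.
\end{proof}

We can now construct the approximate Euler field.

\begin{proposition}\label{prop:V}
There are a locally Lipschitz $(1,0)$-vector field $V$ on $M$ and $\kappa_0>0$ such that, with $\eps(R)=R^{-\kappa_0}$, at each large scale $R$ we have
\begin{align}
\|\db V\|_{L^2(B_1)}+\|\dv V-n\|_{L^2(B_1)}&\leq C\eps(R),\label{eq:V1}\\
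\|Vf-\xi f\|_R&\leq C\eps(R)\|f\|_R\quad\text{for }f\in E.\label{eq:V2}
\end{align}
Moreover $\|V-Z\|_{L^2(B_1)}\to0$ as $R\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: a field away from the singular set.} We use the unscaled metric and put $t=1+r$. Write $J_I=Q_I(F)+J_I'$, where $Q_I$ is weighted homogeneous of degree $d_I-n$ (or zero) and $d(J_I')<d_I-n$. By Lemma~\ref{lem:drop} there is $\kappa>0$ with
\[d(J'_I)\leq d_I-n-2\kappa,\qquad d(K_{Ia})\leq d_I+d_a-n-2\kappa.\]
Summing over increasing tuples, define
\[S=\sum_It^{2(n-d_I)}|J_I|^2,\qquad\mu_I=S^{-1}t^{2(n-d_I)}\overline{J_I},\qquad V_0=\sum_I\mu_IU_I.\]
Here $S>0$ since $F$ is an embedding, and $\sum\mu_IJ_I=1$.

For small $\beta>0$ let $M_\beta=\{\ell\geq t^{1-\beta}\}$. Write $u\lesssim t^j$ if $|u|\leq t^{j+A'\beta}$ on $M_\beta$ for large $t$, with $A'$ independent of $\beta$. Proposition~\ref{prop:nondeg} at scale $t$, together with Lemma~\ref{lem:basis}, gives
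\begin{equation}\label{eq:detect}
|v|\lesssim\sum_at^{1-d_a}|v(F_a)|\quad\text{for }v\in T^{1,0}M.
\end{equation}
By the Cauchy-Binet formula $S^{-1}\lesssim1$. Hence $\mu_I\lesssim t^{n-d_I}$, $\nabla\mu_I\lesssim t^{n-d_I-1}$ and $V_0\lesssim t$. Now
\[V_0(F_a)-d_aF_a=\sum_I\mu_IK_{Ia}\lesssim t^{d_a-2\kappa}.\]
Applying $\db$ to this identity and using \eqref{eq:detect}, we get $\db V_0\lesssim t^{-2\kappa}$. The identity also gives $V_0(J_I)-(d_I-n)J_I\lesssim t^{d_I-n-2\kappa}$ and, by \eqref{eq:detect} again, $U_I-J_IV_0\lesssim t^{d_I-n+1-2\kappa}$. So up to errors $\lesssim t^{-2\kappa}$,
\[\dv V_0=\sum_I\big(J_IV_0(\mu_I)+d_I\mu_IJ_I\big)=\sum_I\mu_I\big(d_IJ_I-V_0(J_I)\big)=n.\]
Fix $\beta<\min(1,\kappa)/2$ so small that on $M_\beta$, for large $t$,
\begin{equation}\label{eq:V0}
|\db V_0|+|\dv V_0-n|+\sum_at^{-d_a}|V_0F_a-d_aF_a|\leq t^{-\kappa}.
\end{equation}
By Lemma~\ref{lem:basis} and \eqref{eq:supE}, the functions $V_0(e_a^R)$ are bounded at points of $M_\beta$ with $t=R$. Proposition~\ref{prop:nondeg} then gives
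\begin{equation}\label{eq:V0bound}
|V_0|\leq Ct(t/\ell)^A\quad\text{on }M_\beta.
\end{equation}

\emph{Step 2: the field is bounded off a small set.} Work at scale $R$, and let $s=5R^{-\beta}$. The set $U=B_4\cap\{\ell>s\}$ lies in $M_\beta$, and $t\geq cR^{1/2}$ on it. So on $U$ we have $|\db V_0|\leq Cs$ and $|V_0|\leq C\ell^{-A}$.

Put $H=1+|V_0|^2$ and $u=\log H$. Let $\zeta\geq0$ be Lipschitz with compact support in $U$, and apply \eqref{eq:bochner} to $V_0$ and $\zeta V_0/H$. We have the Kato inequality
\[\tfrac12|\nabla H|^2\leq|V_0|^2\big(|\nabla V_0|^2+2|\nabla V_0||\db V_0|\big).\]
So the terms not involving $\nabla\zeta$ contribute at least $\zeta\big(|\nabla V_0|^2H^{-2}-C|\nabla V_0||\db V_0|H^{-1}\big)\geq-Cs^2\zeta$. We obtain
\begin{equation}\label{eq:subh}
\int\nabla\zeta\cdot\nabla u\leq\int\nabla\zeta\cdot\Gamma_0+Cs^2\int\zeta,
\end{equation}
for a vector field $\Gamma_0$, independent of $\zeta$, with $|\Gamma_0|\leq Cs$.

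Let $\gamma=1/(8A)$, so that $e^{\gamma u}\leq C\ell^{-1/4}$. Let $\tau$ be a function of $\ell$ which vanishes for $\ell\leq3s/2$ and equals $1$ for $\ell\geq2s$, with $|\nabla\tau|\leq C/s$. Put $y=\tau^2e^{\gamma u}$. Test \eqref{eq:subh} with $\gamma\zeta y$, and use the resulting term $\gamma^2\zeta y|\nabla u|^2$ to absorb the cross terms. This gives, for all $\zeta\geq0$ compactly supported in $B_4$,
\[\int\nabla\zeta\cdot\nabla y\leq\int\nabla\zeta\cdot\Gamma+\int\zeta k,\]
where $\Gamma$ and $k$ are supported in $U$ and satisfy $|\Gamma|\leq Ce^{\gamma u}(s+|\nabla\tau|)$ and $|k|\leq Ce^{\gamma u}(s^2+|\nabla\tau|^2)$. By \eqref{eq:CN} we have $\|y\|_{L^1}\leq C$ and $\|\Gamma\|_{L^2}+\|k\|_{L^1}\leq Cs^{1/4}$.

Solve $-\Delta y_1=k-\dv\Gamma$ on $B_4$ with zero boundary values. A solution of the Dirichlet problem with bounded right hand side is bounded in $L^\infty\cap W^{1,2}$, so by duality $\|y_1\|_{L^1}\leq Cs^{1/4}$. The function $y-y_1$ is subharmonic and bounded in $L^1$, hence bounded above on $B_2$. So for a uniform $C_2$, the set
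\[\Sigma=B_2\cap\{\ell\geq2s\}\cap\{|V_0|>C_2\}\]
has volume at most $Cs^{1/4}$.

\emph{Step 3: cutting off.} Let $\beta'=\beta/(8A+12)$. In the unscaled metric define $V=\tau_0(\ell/t^{1-\beta'})V_0$, where $\tau_0$ vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Consider the annulus $B_1\setminus B_{1/2}$ at scale $R$, and put $s'=R^{-\beta'}$. The cutoff is supported in $\{\ell\geq cs'\}$, has gradient at most $C/s'$, and differs from $1$ on a set of volume at most $Cs'^3$. On its support, $\Sigma$ contributes at most $Cs^{1/4}s'^{-2A}\leq Cs'^3$ to the integral of $|V_0|^2$. With \eqref{eq:V0} we get
\[\int_{B_1\setminus B_{1/2}}\Big(|\db V|^2+|\dv V-n|^2+\sum_aR^{-2d_a}|VF_a-d_aF_a|^2\Big)\leq Cs'.\]
Summing over dyadic annuli and using Lemma~\ref{lem:basis} gives \eqref{eq:V1} and \eqref{eq:V2}, with $\kappa_0=\beta'/4$.

On compact subsets of $\cC_{reg}$ we have $V(e_a^R)\to d_ae_a^\infty$ along subsequences, so $V$ converges to the field $Z$ of the cone. The field $Z$ of $M$ has the same limit in $L^2$, since it converges weakly and $|\nabla\rho|^2=2\rho$. On the annulus $V$ is bounded outside $\Sigma$, and $\Sigma$ contributes $o(1)$. So $V-Z\to0$ in $L^2$ of the annulus, and summing over annuli gives the last claim.
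\end{proof}

\section{The volume ratio}

We measure in three ways how far $M$ is from being a cone with Euler field $V$.

\begin{definition}
Working at scale $R$, let
\[b_1(R)=\|V-Z\|_{L^2(B_1)},\qquad b_2(R)=\inf_\varphi\|\varphi-\rho\|_{L^2(B_1)},\qquad b_3(R)=(\Theta(R)-\Theta_\infty)^{1/2},\]
where $\varphi$ ranges over potentials on $B_1$. Put $b=\max(b_1,b_2,b_3)$ and $\delta(R)=(\Theta(R)-\Theta(2R))^{1/2}$.
\end{definition}

In this section we prove the following, which contains Theorem~\ref{thm:rate}.

\begin{theorem}\label{thm:b}
There are $C,\alpha>0$ such that $b(R)\leq CR^{-\alpha}$ for $R\geq1$.
\end{theorem}

By Laplacian comparison $\Delta\rho=2n-m$ for a non-negative measure $m$, and $m(B_s)=-s^{2n+1}\Theta'(s)$ for almost every $s$. Since $m(B_s)$ is increasing in $s$, at scale $R$ we have $m(B_1)\leq C\delta(R)^2$, and $|\Vol B_s-\Theta(R)s^{2n}|\leq m(B_1)$ for $s\leq1$. So if $k$ is a fixed smooth function on $[0,\infty)$ supported in $[0,1/2]$, then
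\begin{equation}\label{eq:radial}
\int k(\rho)=n2^n\Theta(R)\int_0^\infty k(s)s^{n-1}ds+O(\delta(R)^2).
\end{equation}
The next lemma is a quantitative form of an estimate of Cheeger-Colding \cite{CC}.

\begin{lemma}\label{lem:smooth}
At scale $R$, let $\tilde\rho$ solve $\Delta\tilde\rho=2n$ on $B_1$ with $\tilde\rho-\rho\in W_0^{1,2}(B_1)$. Then
\[\|\tilde\rho-\rho\|_{W^{1,2}(B_1)}+\|\Hess\tilde\rho-g\|_{L^2(B_{1/2})}\leq C\delta(R).\]
\end{lemma}

\begin{proof}
Let $h=\rho-\tilde\rho$, so that $-\Delta h=m$ and $h\geq0$. The function $\tilde\rho$ is uniformly bounded, and hence so is its gradient on $B_{3/4}$. Testing the equation with $h$, and with the solution of $-\Delta\zeta=1$, gives $\int(|\nabla h|^2+h)\leq Cm(B_1)$.

The function $\frac12|\nabla\tilde\rho|^2-\tilde\rho=\frac12|\nabla h|^2+h-\nabla\rho\cdot\nabla h$ has Laplacian $|\Hess\tilde\rho-g|^2$. Test this with a cutoff $G(\rho)$ equal to $1$ on $B_{1/2}$ and supported in $B_{3/4}$. We have $\Delta G(\rho)=k(\rho)-G'(\rho)m$ with $k$ smooth. Every term is clearly $O(m(B_1))$, except for $\int k(\rho)\nabla\rho\cdot\nabla h$. This equals $\int\hat k(\rho)\,dm$, where $\hat k$ is the compactly supported primitive of $k$.
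\end{proof}

\begin{lemma}\label{lem:gauge}
Let $R_i\to\infty$ and $t_i>0$, with $b_2(4R_i)=O(t_i)$ and $\delta(4R_i)=o(t_i)$. Then $b_2(R_i)=o(t_i)$. In particular $b(R)\to0$.
\end{lemma}

\begin{proof}
At scale $R_i$, take potentials $\varphi_i$ on $B_4$ with $\|\varphi_i-\rho\|_{L^2}=O(t_i)$, and take $\tilde\rho_i$ on $B_4$ from Lemma~\ref{lem:smooth}. The harmonic functions $(\varphi_i-\tilde\rho_i)/t_i$ subconverge uniformly on $B_2$ to a Lipschitz function $h$. It is pluriharmonic on the regular part, since $\ddb\tilde\rho_i-\omega=o(t_i)$ in $L^2(B_2)$.

So $Zh$ is holomorphic, and it vanishes at the vertex $o$. Write $Zh=\sum_{d>0}u_d$ with $u_d\in\cA_d$. Integrating along rays gives $h=h(o)+2\re\sum u_d/d$. By Theorem~\ref{thm:DS}(iii) each partial sum is a limit of real parts of elements of $\cO$. Subtracting $t_i$ times these from $\varphi_i$ proves the first claim. For the second take $t_i=1$, and note that $b_2$ is bounded by \eqref{eq:potential}.
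\end{proof}

We now introduce the quantity which plays the role of the H-invariant of the degeneration. It is a form of Bott's residue \cite{Bott}; for an exact Euler field, such residues compute the volume of the link \cite{MSY}.

Let $R\to\infty$ along a sequence, and let $\varphi$ be potentials on $B_8$ at scale $R$ with $\sup|\varphi-\rho|\to0$. These exist by Lemma~\ref{lem:gauge} and the gradient estimate. Since $\Delta(\varphi-\rho)=m$, we have
\begin{equation}\label{eq:cacc}
\|\varphi-\rho\|_{W^{1,2}(B_4)}\leq C\|\varphi-\rho\|_{L^2(B_8)}+C\delta(8R).
\end{equation}
Let $\theta$ be the complex solution of $\Delta\theta=2n$ on $B_4$ with $\theta-V(\varphi)\in W^{1,2}_0(B_4)$. We have $\nabla^{1,0}(V\varphi)=V+O(|\db V|)$ and $\Delta=2\dv\nabla^{1,0}$, so \eqref{eq:V1} gives $\|\theta-V\varphi\|_{W^{1,2}}\leq C\eps$, where $\eps=\eps(R)$. Put $Y=\nabla^{0,1}\varphi$. Then in $L^2(B_4)$,
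\begin{equation}\label{eq:theta}
\theta=V\varphi+O(\eps),\qquad\nabla^{1,0}\theta=V+O(\eps),\qquad Y\theta=\theta+O(\eps).
\end{equation}
Also
\begin{equation}\label{eq:w}
w:=\theta-\rho=(V-Z)(\varphi)+Z(\varphi-\rho)+O(\eps)
\end{equation}
tends to zero in $L^2(B_4)$, and so uniformly on $B_3$ by the gradient estimate.

\begin{definition}
Fix a smooth function $\chi$ on $[0,\infty)$, equal to $1$ on $[0,1/8]$ and to $0$ on $[1/2,\infty)$, with $\int\chi'(s)s^{-1}ds=0$. We define
\[\Res(\varphi)=-\int\theta^{-n}\,Y\big(\chi(\rho)\big).\]
\end{definition}

\begin{lemma}\label{lem:res}
We have $\Res(\varphi)=n2^n\Theta_\infty+O(\eps(R))$.
\end{lemma}

\begin{proof}
Since $\dv Y=n$, \eqref{eq:theta} gives $\dv(\theta^{-n}Y)=O(\eps)$ in $L^2(B_3\setminus B_{1/4})$. So replacing $\eta=\chi(\rho)$ by $\chi(\rho/4)$ changes the integral by $O(\eps)$.

Next let $(\varphi,\theta)$ and $(\varphi',\theta')$ be two pairs satisfying \eqref{eq:theta} on $B_3$, with bounded gradients and with $\theta,\theta'$ uniformly close to $\rho$. Interpolate linearly between them, and denote the derivative along this path by a dot. We have $\nabla^{0,1}Y=\mathrm{Id}$ and $\nabla^{0,1}\dot Y=0$, so $\dv\dot Y=0$ and $[Y,\dot Y]=-\dot Y$. Also $\dot Y\theta=V\dot\varphi+O(\eps)=\dot\theta+O(\eps)$. Integration by parts gives
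\[0=\int\Big(\dv(\theta^{-n}Y)\,\dot Y\eta-\dv(\theta^{-n}\dot Y)\,Y\eta+\theta^{-n}[Y,\dot Y]\eta\Big).\]
Up to $O(\eps)$, the right hand side is $\int(n\theta^{-n-1}\dot\theta\,Y\eta-\theta^{-n}\dot Y\eta)$, which is the derivative of $-\int\theta^{-n}Y\eta$.

The integral defining $\Res$ is scale invariant. Hence two residues at scale $R$, or at scales $R$ and $2R$, differ by $O(\eps(R))$. Choose potentials as above at all the scales $2^jR$, and sum the geometric series. As $j\to\infty$ the residues converge to $-\int_\cC\rho^{1-n}\chi'(\rho)=n2^n\Theta_\infty$.
\end{proof}

Expanding the residue gives our substitute for Jensen's inequality.

\begin{lemma}\label{lem:expand}
With $w=\theta-\rho$, we have
\[\Theta(R)-\Theta_\infty=\frac{n+1}{2^{n+1}}\int w^2\rho^{-n-2}\chi'(\rho)\,Y\rho+O\big(\eps+\delta(R)^2\big)+o\big(\|w\|^2_{L^2(B_1)}\big).\]
\end{lemma}

\begin{proof}
On the support of $\chi'(\rho)$,
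\[\theta^{-n}=(n+1)\rho^{-n}-n\theta\rho^{-n-1}+\tfrac{n(n+1)}2w^2\rho^{-n-2}+O(|w|^3).\]
Let $k_0,k_1$ be the compactly supported functions on $[0,\infty)$ with $k_j'=s^{-n-j}\chi'$. We have $\dv Y=n$ and $\dv(\theta Y)=(n+1)\theta+O(\eps)$. So the first two terms contribute
\[n(n+1)\int\big(k_0(\rho)-\rho k_1(\rho)-wk_1(\rho)\big)+O(\eps)\]
to $\Res(\varphi)$. By \eqref{eq:radial}, the part not involving $w$ is $n(n+1)2^n\Theta(R)-n^22^n\Theta(R)=n2^n\Theta(R)$, up to $O(\delta^2)$.

The condition on $\chi$ says that $\int k_1(s)s^{n-1}ds=0$. So $k_1=sG''+nG'$ for a smooth $G$ supported in $[0,1/2]$. Then $\Delta G(\rho)=2k_1(\rho)-G'(\rho)m$, while $\Delta w=m$. Therefore
\[2\int wk_1(\rho)=\int\big(G(\rho)+wG'(\rho)\big)\,dm=O(\delta^2).\]
The result now follows from Lemma~\ref{lem:res}.
\end{proof}

Since $w$ is complex, the quadratic term has no sign in general. We will show that it does have one at scales where $b$ varies slowly.

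\begin{proposition}\label{prop:key}
There is no sequence $R_i\to\infty$ such that $t_i=b(R_i)$ is positive and satisfies, for each $\lambda\in2^{\mathbb Z}$,
\begin{equation}\label{eq:slow}
b(\lambda R_i)\leq(1+o(1))t_i,\qquad\delta(\lambda R_i)=o(t_i),\qquad\eps(R_i)=o(t_i^2).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that there is one. We work at scale $R_i$ and pass to subsequences freely.

\emph{The limiting vector field.} Fix $\lambda\in2^{\mathbb Z}$ and take $\tilde\rho$ on $B_\lambda$ from Lemma~\ref{lem:smooth}. The field $\tilde X=V-\nabla^{1,0}\tilde\rho$ differs from $V-Z$ by $o(t_i)$ in $L^2$, and both $\db\tilde X$ and $\dv\tilde X$ are $o(t_i)$ in $L^2(B_{\lambda/2})$. Let $\hat X$ solve $\nabla^*\nabla\hat X=0$ on $B_{\lambda/2}$ with the boundary values of $\tilde X$. By \eqref{eq:bochner}, $\hat X-\tilde X=o(t_i)$ in $W^{1,2}$. Since $|\hat X|$ is subharmonic, \eqref{eq:slow} gives $|\hat X|\leq C\lambda t_i$ on $B_{\lambda/4}$ for large $i$, with $C$ independent of $\lambda$.

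It follows that $(V-Z)/t_i$ converges strongly in $L^2_{loc}$ to a holomorphic vector field $X$ on $\cC_{reg}$, with $\dv X=0$ and $|X|\leq Cr$. Pull $X$ back by the $\C$-action generated by $Z$, and evaluate at a fixed point. This gives a bounded entire function, so $X$ is invariant under the action. In particular $X$ preserves each $\cA_d$. The function $q=X(\rho)$ is invariant under the Reeb flow, is homogeneous of degree two, and satisfies $\nabla^{1,0}q=X$.

By Lemma~\ref{lem:gauge} we have $b_2(\lambda R_i)=o(t_i)$ for each $\lambda$. So we can choose the potentials with $\varphi-\rho=o(t_i)$ in $L^2(B_{16})$. By \eqref{eq:cacc} and \eqref{eq:w}, $w/t_i\to q$ strongly in $L^2(B_4)$. Thus $q$ is also the limit of the harmonic functions $(\theta-\varphi)/t_i$. So $\Delta q=0$ and $|\nabla q|\leq Cr$.

\emph{The function $q$ is real.} We first use the argument of Matsushima's theorem, as in \cite{HS,Chiu}. The field $X'=\nabla^{1,0}\bar q$ is harmonic, since $\cC_{reg}$ is Ricci-flat. It is invariant under the $\C$-action, so $\nabla_{\bar Z}X'=0$. Hence $\db^*\db X'=0$, with the adjoint taken for the weight $e^{-\rho}$. For cutoff functions $\zeta$ on $\cC_{reg}$ this gives
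\[\int\zeta^2|\db X'|^2e^{-\rho}\leq4\int|\nabla\zeta|^2|X'|^2e^{-\rho}.\]
The right hand side can be made arbitrarily small as $\zeta\to1$, so $X'$ is holomorphic.

Thus $X=X_1+iX_2$, where $X_1=\nabla^{1,0}\re q$ and $X_2=\nabla^{1,0}\im q$ are holomorphic and preserve each $\cA_d$. The real fields $J\nabla\re q$ and $J\nabla\im q$ are divergence-free and tangent to the level sets of $r$, and they act on holomorphic functions as $iX_1$ and $iX_2$. So $X_1$ and $X_2$ are Hermitian on $\cA_d$ for the $L^2(B_1)$ inner product.

We claim that $X$ is also Hermitian on $\cA_d$ for $d\leq D$. Write $e_a=e_a^{R_i}$, and suppose that $d_a=d_{a'}=d$. Then $\xi e_a-d\,e_a$ has degree less than $d$, so it is orthogonal to $e_{a'}$. By \eqref{eq:V2},
\[\langle Ve_a,e_{a'}\rangle=d\,\delta_{aa'}+O(\eps).\]
On the other hand, since $e_a$ is holomorphic and harmonic,
\[\int_{B_1}Z(e_a)\bar e_{a'}=\int_{B_1}\big(\tfrac12-\rho\big)\nabla e_a\cdot\nabla\bar e_{a'},\]
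which is a Hermitian matrix. Subtracting, dividing by $t_i$ and passing to the limit proves the claim.

So $iX_2$ is both Hermitian and skew-Hermitian on $\cA_{\leq D}$. As this space generates the coordinate ring, $X_2=0$. Thus $\im q$ is constant, and it vanishes by homogeneity.

\emph{Conclusion.} Divide the formula of Lemma~\ref{lem:expand} by $t_i^2$. The functions $Y\rho$ are bounded and converge to $\rho$ in measure, and $q/\rho$ is constant along rays. Since $\int\chi'=-1$, we obtain
\begin{equation}\label{eq:sign}
\lim_{i\to\infty}\frac{\Theta(R_i)-\Theta_\infty}{t_i^2}=-\frac{n(n+1)}2\int_{B_1\subset\cC}\Big(\frac q\rho\Big)^2.
\end{equation}
The left hand side is non-negative and $q$ is real, so both sides vanish. Hence $b_3(R_i)=o(t_i)$ and $X=\nabla^{1,0}q=0$, which gives $b_1(R_i)=o(t_i)$. We already know that $b_2(R_i)=o(t_i)$. This contradicts $t_i=b(R_i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:b}]
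Put $u_j=b(2^j)$ and $v_j=\Theta(2^j)-\Theta_\infty$ for $j\geq0$. It is enough to show that $u_j$ decays exponentially. Assuming that it does not, we construct a sequence satisfying \eqref{eq:slow}.

Given an integer $i$ and an index $J$ with $u_J>0$, let $j$ maximise $u_je^{-|j-J|/i}$. Then
\begin{equation}\label{eq:pick}
u_k\leq e^{|k-j|/i}u_j\quad\text{for all }k,\qquad u_j\geq e^{|j-J|/i}u_J.
\end{equation}
Suppose that $J=J_i\geq i^2$ is chosen with $u_J\geq ce^{-J/i^2}$, for a fixed $c>0$. Since $u$ is bounded, we get $j/J\to1$ and $u_j\geq e^{-o(j)}$ as $i\to\infty$. So $R_i=2^j$ satisfies the first and third conditions in \eqref{eq:slow}. It remains to choose $J$ so that $v_{j+l}-v_{j+l+1}=o(u_j^2)$ for each fixed $l$.

If $v_j$ decays exponentially then this is automatic, and a suitable $J$ exists because $u_j$ does not decay exponentially.

Otherwise $e^{k/i^3}v_k$ is unbounded. So there is $L\geq i^3$ with $v_k\leq e^{(L-k)/i^3}v_L$ for all $k\leq L$. Take $J=L-2i^2$. For large $i$ we have $u_J^2\geq v_L\geq v_0e^{-L/i^3}$, which gives the required lower bound on $u_J$. If $|j-J|\leq i^2$, then for large $i$
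\[v_{j+l}-v_{j+l+1}\leq(e^{4/i}-1)v_L\leq(e^{4/i}-1)u_j^2.\]
If $|j-J|>i^2$, then $v_{j+l}\leq e^{4|j-J|/i^3}v_L$ for large $i$, while $u_j^2\geq e^{2|j-J|/i}v_L$ by \eqref{eq:pick}. So $v_{j+l}\leq e^{-i}u_j^2$.

In every case \eqref{eq:slow} holds, contradicting Proposition~\ref{prop:key}.
\end{proof}

\begin{remark}
At a singular point, with $R\to0$, monotonicity makes the analogue of the left hand side of \eqref{eq:sign} non-positive. There is then no contradiction, in agreement with the existence of strictly semistable singularities.
\end{remark}

\section{Applications to the tangent cone}

We now show that the rate in Theorem~\ref{thm:b} leaves no room for a second degeneration.

\begin{proposition}\label{prop:norms}
As $R\to\infty$, the Hermitian forms $f\mapsto\|R^{-\xi}f\|_R^2$ on $E$ converge to a positive definite form.
\end{proposition}

\begin{proof}
Put $I_R(f)=R^{-2n}\int_{B_R}|f|^2=\Theta(R)\|f\|_R^2$. Applying the divergence theorem to $|f|^2\nabla\rho$, for almost every $R$ we have
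\[R\frac d{dR}I_R(f)=R^{-2n}\Big(2\re\int_{B_R}Z(f)\bar f-\int_{B_R}|f|^2dm\Big).\]
Write $Zf=\xi f+(Vf-\xi f)-(V-Z)f$. For $f\in E$ non-zero, the term $\xi f$ cancels against the derivative of $R^{-\xi}$. So by \eqref{eq:supE} and \eqref{eq:V2},
\[\Big|R\frac d{dR}\log I_R(R^{-\xi}f)\Big|\leq C\big(\eps(R)+b_1(R)+\delta(R)^2\big).\]
By Theorem~\ref{thm:b} the right hand side is integrable against $dR/R$. So $I_R(R^{-\xi}f)$ has a positive limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:norms} and Theorem~\ref{thm:DS}(iii), along some sequence $R_i\to\infty$ the functions $R_i^{-d_a}F_a$ converge to a basis $(F_a^\infty)$ of $\cA_{\leq D}$. By \eqref{eq:V2} and the convergence of $V$ to $Z$, we have $F_a^\infty\in\cA_{d_a}$.

Let $\bar P$ be a weighted homogeneous polynomial of degree $d$ which vanishes on $W$. Then $d(\bar P(F))<d$, so $\bar P(F^\infty)=\lim R_i^{-d}\bar P(F)=0$. Thus $\bar F_a\mapsto F_a^\infty$ defines a graded ring homomorphism $\gr\cO\to\bigoplus\cA_d$. It is surjective by the choice of $D$. The graded pieces on the two sides have the same finite dimensions, so it is an isomorphism.
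\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
We may assume that $D\geq d$ and that $f$ is one of the $F_a$. Proposition~\ref{prop:norms} shows that $R^{-d}\|f\|_R$ has a positive limit. By \eqref{eq:supE}, $\|f\|_R$ is comparable to $\sup_{B_R}|f|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
By Theorem~\ref{thm:main}, we can lift the coordinates of $\cC$ to functions $G=(G_0,\dots,G_n)$ in $\cO$ whose classes generate $\gr\cO$. By induction on the degree, each element of $\cO_{\leq d}$ is a polynomial in $G$ of weighted degree at most $d$. In particular $P(G)=-Q(G)$ for some $Q$ of smaller degree than $P$. The top part of any relation among the $G_j$ is divisible by $P$, so by induction the relation is divisible by $P+Q$. Hence $M=\Spec\cO=\{P+Q=0\}$.

For $\cC=\C\times\C^2/\{\pm1\}$ we have $P=x_1^2+x_2^2+x_3^2$, where the $x_j$ have degree $2$ and the coordinate $z$ on $\C$ has degree $1$. Completing the square, $M\cong\{x_1^2+x_2^2+x_3^2=Q_0(z)\}$ with $\deg Q_0\leq3$. Since $M$ is smooth, $Q_0$ is non-zero with simple roots, and so the third Betti number of $M$ is at most $2$. The threefold $\{x_1^2+x_2^2+x_3^2=z^4+1\}$ is homotopy equivalent to a bouquet of three $3$-spheres. It is Stein with $H^2=0$, so any Calabi-Yau metric on it is $\partial\bar\partial$-exact, and its third Betti number is $3$.
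\end{proof}

\begin{remark}
Exactness of $\omega$ was used for Theorem~\ref{thm:DS}, for Proposition~\ref{prop:nondeg}, and to define the residue. For the last of these, a potential with polynomially small error should suffice. We expect Theorems~\ref{thm:main} and~\ref{thm:rate} to hold without exactness, but we have not proved this.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bott} R. Bott, \emph{Vector fields and characteristic numbers}, Michigan Math. J. 14 (1967).

\bibitem{CC} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

\bibitem{CT} J. Cheeger and G. Tian, \emph{On the cone structure at infinity of Ricci flat manifolds with Euclidean volume growth and quadratic curvature decay}, Invent. Math. 118 (1994).

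\bibitem{CSW} X. Chen, S. Sun and B. Wang, \emph{K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability}, Geom. Topol. 22 (2018).

\bibitem{Chiu} S.-K. Chiu, \emph{Subquadratic harmonic functions on Calabi-Yau manifolds with maximal volume growth}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{CM} T. Colding and W. Minicozzi, \emph{On uniqueness of tangent cones for Einstein manifolds}, Invent. Math. 196 (2014).

\bibitem{CH} R. Conlon and H.-J. Hein, \emph{Classification of asymptotically conical Calabi-Yau manifolds}, Duke Math. J. 173 (2024).

\bibitem{CR} R. Conlon and F. Rochon, \emph{New examples of complete Calabi-Yau metrics on $\C^n$ for $n\geq3$}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ec. Norm. Sup\'er. 15 (1982).

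\bibitem{DeSz} R. Dervan and G. Sz\'ekelyhidi, \emph{The K\"ahler-Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020).

\bibitem{DS} S. Donaldson and S. Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. 107 (2017).

\bibitem{GKSS} B. Guo, S. Ko{\l}odziej, J. Song and J. Sturm, \emph{H\"older estimates for degenerate complex Monge-Amp\`ere equations}, preprint (2025).

\bibitem{HMQWZ} J. Han, M. Miao, L. Qi, L. Wang and T. Zhang, \emph{Stable degenerations of log Fano fibration germs}, arXiv:2603.09269.

\bibitem{He} W. He, \emph{K\"ahler-Ricci soliton and H-functional}, Asian J. Math. 20 (2016).

\bibitem{HS} H.-J. Hein and S. Sun, \emph{Calabi-Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES 126 (2017).

\bibitem{Li} Y. Li, \emph{A new complete Calabi-Yau metric on $\C^3$}, Invent. Math. 217 (2019).

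\bibitem{Liu} G. Liu, \emph{Compactification of certain K\"ahler manifolds with nonnegative Ricci curvature}, Adv. Math. 382 (2021).

\bibitem{MSY} D. Martelli, J. Sparks and S.-T. Yau, \emph{Sasaki-Einstein manifolds and volume minimisation}, Comm. Math. Phys. 280 (2008).

\bibitem{Ng} T.-T. Nghiem, \emph{K-stable valuations and Calabi-Yau metrics on affine spherical varieties}, preprint (2024).

\bibitem{SZ} S. Sun and J. Zhang, \emph{No semistability at infinity for Calabi-Yau metrics asymptotic to cones}, Invent. Math. 233 (2023).

\bibitem{SZ2} S. Sun and J. Zhang, \emph{K\"ahler-Ricci shrinkers and Fano fibrations}, arXiv:2410.09661.

\bibitem{Sz1} G. Sz\'ekelyhidi, \emph{Degenerations of $\C^n$ and Calabi-Yau metrics}, Duke Math. J. 168 (2019).

\bibitem{Sz2} G. Sz\'ekelyhidi, \emph{Uniqueness of some Calabi-Yau metrics on $\C^n$}, Geom. Funct. Anal. 30 (2020).

\bibitem{TZZZ} G. Tian, S. Zhang, Z. Zhang and X. Zhu, \emph{Perelman's entropy and K\"ahler-Ricci flow on a Fano manifold}, Trans. Amer. Math. Soc. 365 (2013).

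\end{thebibliography}

\end{document}
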